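\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Corr}{Corr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Slow decorrelation with general weights]{Slow decorrelation in last passage percolation with general weights in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fluctuations of a growing interface are expected to persist along characteristics for a time comparable to the age of the interface. Corwin, Ferrari and P\'ech\'e deduced persistence over times $t^\nu$, $\nu<1$, from limit theorems for the passage time. Such theorems are known only for exactly solvable models.

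We prove slow decorrelation for directed last passage percolation with light-tailed i.i.d.\ weights, in every dimension and every interior direction. We assume only that the largest weight, if it is an atom, is subcritical for oriented percolation. No limit law, scaling exponent or regularity of the limit shape is needed. On the scale of the standard deviation, the fluctuation is asymptotically constant on every time window of length $o(t)$, and it is not so on windows of length of order $t$. The same holds for flat initial conditions.
\end{abstract}

\maketitle

\section{Introduction}

An interface growing by the mechanism of Kardar, Parisi and Zhang (KPZ) \cite{KPZ} has, at time $t$, fluctuations which are believed to be correlated only over distances much smaller than $t$. In one space dimension their size is $t^{1/3}$ and their range is $t^{2/3}$. The characteristic lines of the macroscopic evolution are exceptional: along them a fluctuation should survive for a time of order $t$. Ferrari \cite{Fer} called this \emph{slow decorrelation} and proved it for the polynuclear growth model. The stationary exclusion process was treated in \cite{BFP}.

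Corwin, Ferrari and P\'ech\'e \cite[Theorem 2.1]{CFP} found a criterion valid for last passage percolation (LPP) in any dimension. Let $L_t$ be the passage time to the point $tp$ and let $g(p)$ be its rate of growth. Suppose that $L_t$, $L_{t+s}$ and the passage time between the two endpoints converge in law after centering and scaling by powers of $t$, the first two to the same limit. In the point to point geometry their conclusion is that, for $s=t^\nu$ with $\nu<1$,
\begin{equation}\label{eq:intro}
L_{t+s}-L_t-s\,g(p)\quad\text{is negligible compared with the fluctuations of }L_t .
\end{equation}
Among i.i.d.\ lattice models, these hypotheses have been verified for exponential and geometric weights in the plane.

For solvable models much more is now known. A functional version of \eqref{eq:intro} was proved in \cite{CLW}. The two-time covariance was predicted in \cite{FS} and analyzed in \cite{FO,BG,BGZ}, and at positive temperature in \cite{CGH,BSeS}. The whole window $s=o(t)$ follows from convergence to the directed landscape \cite{DV}. Progress without solvability concerns other questions. Basu, Sidoravicius and Sly \cite{BSS} studied concentration on the scale of the standard deviation for rotationally invariant planar first passage percolation, and Armstrong and Bou-Rabee \cite{ABR} bounded the fluctuations of such models in every dimension. Both works use that the limit shape is a ball. On the lattice, differentiability of the planar LPP shape was obtained recently in \cite{JRS}, following \cite{OAI}. We know of no earlier proof of \eqref{eq:intro} for an i.i.d.\ point to point model which is not solvable, nor for any such model in space dimension $d\ge2$.

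Here we remove the distributional hypotheses. For a class of i.i.d.\ weights containing all continuous bounded laws and all log-concave densities, we prove \eqref{eq:intro} in every dimension and every interior direction. The statement holds uniformly over windows $s=o(t)$, and fails when $s$ is of order $t$.

As in \cite{CFP}, we start from superadditivity: $L_{t+s}$ is the sum of $L_t$, an independent passage time over the distance $s$, and a nonnegative compensator. Two things must then be proved without a limit theorem. The first is that fluctuations over a distance $o(t)$ are small compared with those over the distance $t$. We show that otherwise one could add a jump to the partial sums of a geodesic, without moving the geodesic elsewhere, for less entropy than is needed to specify the position of the jump. The second is that the compensator is small at every $t$. We show that otherwise there would be arbitrarily many disjoint, nearly optimal paths, and we rule this out.

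\subsection*{Outline}
Section~\ref{sec:main} states the theorem and reduces it to two propositions. Section~\ref{sec:tools} contains general estimates on passage times. The propositions are proved in Sections~\ref{sec:growth} and~\ref{sec:comp}. Section~\ref{sec:apps} treats two-time correlations, the corner growth model, flat initial conditions and directed first passage percolation.

\section{Slow decorrelation without a limit theorem}\label{sec:main}

Let $d\ge1$ and $D=d+1$. The \emph{time} of $x\in\R^D$ is $\tau(x)=x_1+\dots+x_D$. A path in $\Z^D$ takes steps $e_1,\dots,e_D$. Its \emph{vertices} are all its points except the last, and two paths are \emph{disjoint} if they share no vertex. Let $(\omega_x)_{x\in\Z^D}$ be i.i.d.\ real weights with law $\mu$. Let $L(x,y)$ be the largest sum of weights over the vertices of a path from $x$ to $y$, or $-\infty$ if there is no such path. We assume:
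\begin{itemize}
\item[(W1)] There is $b_0>0$ such that, for all $w\ge0$,
\[
\mu[w+b_0,\infty)\le\tfrac12\mu[w,\infty),\qquad \mu(-\infty,-w-b_0]\le\tfrac12\mu(-\infty,-w].
\]
\item[(W2)] If the support of $\mu$ has a largest point, its mass is smaller than the critical probability $\vec p_c$ of oriented site percolation on $\Z^D$.
\end{itemize}
Condition (W1) holds for bounded laws, log-concave densities, and the geometric and Poisson laws. Condition (W2) holds whenever $\mu$ is continuous or unbounded above. It excludes the flat edge of Durrett and Liggett \cite{DL}.

By the shape theorem \cite{Mar} there is a concave homogeneous function $g$ such that $L(0,z_k)/k\to g(z)$ in $L^1$ whenever $z_k/k\to z\in(0,\infty)^D$. For $p\in(0,\infty)^D$ put
\[
L_t=L(0,\fl{tp}),\qquad \sigma(t)=\sqrt{\Var L_t}.
\]

\begin{theorem}\label{thm:main}
Assume \textup{(W1)} and \textup{(W2)}, and fix $d\ge1$ and $p\in(0,\infty)^{D}$. As $t\to\infty$, the variables $(L_t-tg(p))/\sigma(t)$ are tight and have no constant subsequential limit. Moreover:
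\begin{enumerate}
\item If $s=o(t)$, then
\[
\frac1{\sigma(t)}\sup_{|s'|\le s}\big|L_{t+s'}-L_t-s'g(p)\big|\longrightarrow0\qquad\text{in $L^q$, for every }q<\infty .
\]
\item For every $\eps>0$ there is $c>0$ such that, for all large $t$ and all $s\ge\eps t$,
\[
\inf_{b\in\R}\PP\big(|L_{t+s}-L_t-b|\ge\sigma(t)\big)\ge c .
\]
\item There are $C,\chi>0$ such that, for $C\le s\le t$, we have $\sigma(s)\le C(s/t)^\chi\sigma(t)$ and
\[
\frac{\sigma(s)}C\le\frac1t\int_t^{2t}\E\big|L_{t'+s}-L_{t'}-sg(p)\big|\,dt'\le C\sigma(s).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Parts (1) and (2) determine the window of slow decorrelation exactly. The size of the increment in (3) is obtained only on average over the starting time; for a given starting time our proof of (1) gives no rate. We identify neither an exponent nor a limit law. The criterion of \cite{CFP} also allows dependent and inhomogeneous environments, which we do not treat.
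\end{remark}

We normalize $\tau(p)=1$ and fix $h\in\R^D$ with $g(x)\le h\cdot x$ for all $x$ and $g(p)=h\cdot p$. From now on the \emph{weight} of a path from $x$ to $y$ means its sum of weights minus $h\cdot(y-x)$. We write
\[
X(x,y)=L(x,y)-h\cdot(y-x),\qquad X(z)=X(0,z),\qquad \alpha(z)=-\E X(z).
\]
Arguments of $X$ are always lattice points. For $x\le y\le z$ we have $X(x,z)\ge X(x,y)+X(y,z)$, and the two summands are independent. Hence $\alpha$ is subadditive and nonnegative. Constants $c,C$ depend only on $\mu,d,p,h$ unless indicated otherwise.

\begin{proposition}\label{prop:scale}
There are a nondecreasing function $r$ and $\chi>0$ such that
\begin{equation}\label{eq:ratio}
c(n/m)^\chi\le r(n)/r(m)\le C(n/m)^{1-\chi},\qquad1\le m\le n,
\end{equation}
and such that, for every $M$, all large $n$ and all $z$ within distance $\log n$ of $np$,
\begin{equation}\label{eq:tails}
\E e^{c|X(z)|/r(n)}\le C,\qquad \PP\big(X(z)\ge Mr(n)\big)\ge c_M>0 .
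\end{equation}
\end{proposition}

\begin{proposition}\label{prop:comp}
If $z=tp+O(1)$ and $z'=(t+s)p+O(1)$ with $0\le s=o(t)$, then $\alpha(z)-\alpha(z')\le o(r(t))$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $X_{t,t'}=X(\fl{tp},\fl{t'p})$, so that $X_{0,t}=L_t-tg(p)+O(1)$. By \eqref{eq:tails}, $X_{0,t}/r(t)$ is bounded in every $L^q$ and its subsequential limits are unbounded above. This gives $\sigma\asymp r$ and the first assertion.

(1) We may assume that $s\to\infty$. Let $t_\pm=t\pm s$, and let $\Omega$ be the supremum of $-X_{t_1,t_2}$ over $t_-\le t_1\le t_2\le t_+$. Subdivide $[t_-,t_+]$ dyadically, down to a large constant length. Every subinterval is a union of at most two dyadic intervals of each generation and two intervals of bounded length. So superadditivity, \eqref{eq:tails} and \eqref{eq:ratio} give
\[
\|\Omega\|_q\le C_q\sum_j(j+1)\,r(2^{1-j}s)+C_q\log s\le C_q\,r(s)=o(r(t)).
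\]
For $t'\in[t_-,t_+]$ we have $X_{0,t_-}-\Omega\le X_{0,t'}\le X_{0,t_+}+\Omega$. Finally,
\[
X_{0,t_+}=X_{0,t_-}+X_{t_-,t_+}+Z,\qquad Z\ge0 .
\]
Here $\|X_{t_-,t_+}\|_q=o(r(t))$, and $\E Z=o(r(t))$ by Proposition~\ref{prop:comp}. Since $Z/r(t)$ is bounded in every $L^q$, it tends to zero in every $L^q$.

(2) The variable $Y=X_{0,t+s}-X_{0,t}$ is at most $Cr(t+s)$ with probability at least $1/2$. Also $Y\ge X_{t,t+s}$ and $r(t+s)\le C_\eps r(s)$. By \eqref{eq:tails}, $Y\ge Cr(t+s)+2\sigma(t)$ with probability at least $c_\eps$.

(3) The first inequality is \eqref{eq:ratio}. With $\alpha_t=\alpha(\fl{tp})$, the decomposition used in (1) gives
\[
cr(s)\le\E X_{t',t'+s}^+\le\E|X_{0,t'+s}-X_{0,t'}|\le Cr(s)+\alpha_{t'}-\alpha_{t'+s}.
\]
The integral of $\alpha_{t'}-\alpha_{t'+s}$ over $[t,2t]$ is at most $\int_t^{t+s}\alpha_{t'}\,dt'\le Csr(t)\le Ctr(s)$.
\end{proof}

\section{Estimates for passage times}\label{sec:tools}

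For $z\in\Z_+^D$ let $\psi_\lambda(z)=\lambda^{-1}\log\E e^{\lambda X(z)}$, with $\psi_0=-\alpha$. This is nondecreasing in $\lambda$ and superadditive in $z$. For small $|\lambda|$ we have $|\psi_\lambda(z)|\le C\tau(z)$. Let $\Psi_\lambda$ be its least concave homogeneous majorant on $\R_+^D$. By Fekete's lemma, $\psi_\lambda(z_k)/k\to\Psi_\lambda(z)$ when $z_k/k\to z\in(0,\infty)^D$. Put $\Delta=-\Psi_0$, and $\Delta=\infty$ outside $\R_+^D$. Then $\Delta$ is nonnegative, convex and homogeneous, and $\Delta(p)=0$.

\subsection{Comparison of exponential moments}
By (W2) we can fix $b_1<b_2$ with $\mu(b_1,\infty)<\vec p_c$ and $\mu[b_2,\infty)>0$. A site is \emph{low} if its weight is at most $b_1$, and \emph{high} otherwise. To \emph{raise} a low site is to resample its weight from $\mu$ conditioned on $[b_2,\infty)$. Let $N_x$ count the endpoints of paths of $R$ steps from $x$ with only high vertices. Subcritical clusters have finite mean size \cite{AB}, so we can fix $R$ with $\E N_x\le1/8$.

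Let $\theta(x)=\min(x^2,|x|)$. Condition (W1) implies that the monotone map $U$ sending the symmetric exponential law to $\mu$ satisfies $\sup_x(U(x+1)-U(x))<\infty$. By Gozlan, Roberto, Samson, Shu and Tetali \cite{GRSST}, this is equivalent to the following weak transport inequalities. For every law $\nu$ with finite mean, and for either assignment of the laws $\mu,\nu$ to variables $V,V'$, there is a coupling with
\begin{equation}\label{eq:transport}
\E\,\theta\big(V-\E[V'\mid V]\big)\le C\,H(\nu\mid\mu),
\end{equation}
where $H(\cdot\mid\cdot)$ is relative entropy.

The next lemma replaces, for general weights, known inequalities for convex functions of Gaussian variables \cite{PV,Chen}. Its proof uses Marton's sequential coupling \cite{Marton}.

\begin{lemma}\label{lem:extra}
There are $A\ge2$ and $\lambda_1>0$ such that, for $z\in\Z_+^D$ and $0<A\lambda\le\lambda_1$,
\[
2\,|\psi_{\pm\lambda}(z)+\alpha(z)|\le\psi_{A\lambda}(z)+\alpha(z)+A .
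\]
\end{lemma}

\begin{proof}
Write $X=X(z)$ and list the sites $0\le x\le z$ in order of nondecreasing time. Let $Q$ have density proportional to $e^{\pm\lambda X}$, and let $H=H(Q\mid\PP)$. Let $\omega^1,\omega^0$ have laws $Q,\PP$ for the plus sign and $\PP,Q$ for the minus sign. In both cases
\[
G:=\E X(\omega^1)-\E X(\omega^0)=|\psi_{\pm\lambda}-\psi_0|+H/\lambda .
\]
Sample $\omega^1$ first. Then sample $\omega^0$ site by site with fresh randomness, coupling the two conditional laws at $x$ given the earlier sites by \eqref{eq:transport}, with $V=\omega_x^1$. Let $\mathcal F_x$ contain all information at sites before $x$. Let $H_x$ be the entropy relative to $\mu$ of the conditional law at $x$ of the field with law $Q$. By the chain rule, $\E\sum H_x=H$. Put
\[
\delta_x=\omega^1_x-\E[\omega_x^0\mid\mathcal F_x,\omega_x^1],\qquad\eps_x=\min(\delta_x^+,1).
\]
Then $\E\sum\eps_x^2\le\E\sum\theta(\delta_x)\le CH$ and $\delta_x\le\eps_x+\theta(\delta_x)$. Let $\pi$ be an optimal path for $\omega^1$. Evaluating $\omega^0$ along $\pi$ gives
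\begin{equation}\label{eq:G}
G\le\E\sum_{x\in\pi}\delta_x\le\E\sum_{x\in\pi}\eps_x+CH .
\end{equation}

We now gain a comparable amount by raising sites of $\omega^1$. Since a high site cannot be raised, we pass $\eps_x$ forward until a low site is reached. Set $\kappa_0=0$ and
\[
\kappa_y=\min\Big\{1,\ \max_{x=y-e_i}\big(\eps_x+\kappa_x\one_{\{x\text{ high in }\omega^1\}}\big)\Big\}.
\]
Iterating this $R$ times shows that $\sum\kappa_y^2\le C\sum\eps_x^2+2\sum\kappa_x^2N_x(\omega^1)$, where only paths between $0$ and $z$ are counted in $N_x$. The variable $N_x$ is bounded and depends on boundedly many sites $x'\ge x$. Coupling these one at a time to i.i.d.\ weights and using Pinsker's inequality,
\[
\E[N_x\mid\mathcal F_x]\le\tfrac18+C\sum_{x'}\E[H_{x'}^{1/2}\mid\mathcal F_x]\le\tfrac14+C\sum_{x'}\E[H_{x'}\mid\mathcal F_x].
\]
As $\kappa_x\le1$ is $\mathcal F_x$-measurable, it follows that $\E\sum\kappa_x^2\le CH$.

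Obtain $\omega^2$ from $\omega^1$ by raising each low site $x$ independently with probability $\kappa_x$. Summing the recursion along $\pi$, and using $\min(1,u)\ge u-u^2$, we get
\[
\sum_{x\in\pi\text{ low}}\kappa_x\ge\sum_{x\in\pi}\eps_x-1-\sum_x(\eps_x+\kappa_x)^2 .
\]
With \eqref{eq:G} this yields $\E X(\omega^2)\ge\E X(\omega^1)+cG-CH-C$.

Raising changes the conditional density $f$ at $x$ to a density $f'$ with $|f'-f|\le C\kappa_x(1+f)$. For $\varphi(u)=u\log u-u+1$ this implies $\varphi(f')\le C(\varphi(f)+\kappa_x^2)$. By the chain rule and convexity, the law of $\omega^2$ has relative entropy at most $CH$. The Gibbs variational principle now gives
\[
\psi_{A_0\lambda}\ge\E X(\omega^2)-\frac{CH}{A_0\lambda}\ge\E X(\omega^1)+c|\psi_{\pm\lambda}-\psi_0|-C
\]
for $A_0$ large and $\lambda$ small, because the term $cH/\lambda$ in $cG$ absorbs the others. Thus
\[
\psi_{A_0\lambda}-\psi_0\ge(1+c)(\psi_\lambda-\psi_0)-C,\qquad \psi_{A_0\lambda}-\psi_0\ge c(\psi_0-\psi_{-\lambda})-C .
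\]
Iterating the first inequality a bounded number of times proves the lemma.
\end{proof}

\subsection{Scales and cells}
We decrease $\lambda_1$ so that $\Psi_{2\lambda_1}$ is finite, and define
\[
1/r(n)=\max\{\lambda\le\lambda_1:\ n\lambda\Psi_\lambda(p)\le1\}.
\]
Then $r(n)$ is nondecreasing and $r(n)/n$ is nonincreasing. Lemma~\ref{lem:extra} gives $2\Psi_\lambda(p)\le\Psi_{A\lambda}(p)$, so $r(2An)\le Ar(n)$. This proves the upper bound in \eqref{eq:ratio}.

In place of boxes with a prescribed transversal exponent we use the sets
\[
B(n,s)=\{y\in\R^D:\ \Delta(np+y)+\Delta(np-y)\le s\}.
\]
They are convex, symmetric and increasing in both parameters, and $B(qn,qs)=qB(n,s)$. The set $B(n,s)$ lies in $\{-np\le y\le np\}$. It contains the segment from $-np$ to $np$ and the ball of radius $c\min(n,s)$.

If $z\in qB(n,s)\cap\Z_+^D$ and $\lambda\ge0$, then $\Psi_\lambda(z)\le\Psi_\lambda(qnp)+\Delta(qnp-z)$. Therefore
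\begin{equation}\label{eq:upper}
\psi_{1/r(n)}(z)\le q\,(r(n)+s).
\end{equation}
Next let $w_1,\dots,w_k\in\Z_+^D$ have their sum in $qB(n,s)$, where $s\ge r(n)$, and put $\Sigma=\sum\Delta(w_i)$. For $0<\lambda\le1/(Ar(n))$,
\begin{equation}\label{eq:skeleton}
\sum_i\psi_\lambda(w_i)\le qs-\Sigma/2+kA,\qquad w_i\in(q+\Sigma/s)B(n,s).
\end{equation}
The first claim follows from Lemma~\ref{lem:extra}, $\alpha\ge\Delta$ and \eqref{eq:upper}. The second holds because subadditivity gives $\Delta(qnp+w_i)+\Delta(qnp-w_i)\le qs+\Sigma$.

The cost of joining prescribed points is measured by a second scale. Let $a(n)$ be the smallest number at least $r(n)$ such that
\begin{equation}\label{eq:a}
\E|X(z)|\le a(n)+12s\qquad\text{whenever }m\le n,\ s\ge0,\ z\in mp+\tfrac12B(m,s).
\end{equation}
It is finite and nondecreasing.

Let $\eta=1/(100D)$. We take $n_0$ large and $\lambda_1$ small, so that $\eta B(n,s)$ contains the ball of radius $10D$ whenever $n\ge n_0$ and $s\ge a(n)$. For such $n,s$, and $B=B(n,s)$, a \emph{net} is a maximal set of lattice points whose nonzero differences lie outside $\eta B$. Every lattice point is within $\eta B$ of the net. By comparing volumes, a translate of $qB$ with $q\ge1$ contains at most $Cq^D$ net points. Put
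\[
X^*(x,y)=\max\{X(x',y'):\ x'\in x+\tfrac14B,\ y'\in y+\tfrac14B\}.
\]

\begin{lemma}\label{lem:max}
Let $n\ge n_0$, $s\ge a(n)$ and $v=\fl{np}$. For $u\in\R$ and $\zeta>13s$,
\[
\PP\big(X(y-x+2v)\ge u-2\zeta\big)\ge(1-13s/\zeta)^2\,\PP\big(X^*(x,y)\ge u\big).
\]
In particular $\E F(X^*(x,y))\le4\,\E F(X(y-x+2v)+52s)$ for nondecreasing $F\ge0$.
\end{lemma}

\begin{proof}
This is Ottaviani's argument. Reveal the weights in order of time, and stop at the first time $\tau(y')$ at which an admissible pair has $X(x',y')\ge u$. The variable $X(y',y+v)$ uses only unrevealed weights, and $y+v-y'\in np+\frac12B$. By \eqref{eq:a} it is at least $-\zeta$ with probability at least $1-13s/\zeta$. With the endpoint now fixed at $y+v$, repeat the argument backwards in time to move the starting point to $x-v$.
\end{proof}

We use the van den Berg--Kesten (BK) inequality \cite{BK} in the following form.

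\begin{lemma}\label{lem:BK}
Let $\mathcal P_1,\dots,\mathcal P_k$ be finite families of paths, and let $F\ge0$ be nondecreasing in each of its $k$ variables. Let $Y$ be the largest value of $F$ at the weights of pairwise disjoint paths $\pi_i\in\mathcal P_i$, or $0$ if there are none. Then $\E Y\le\E F(Y_1,\dots,Y_k)$, where the $Y_i$ are independent and $Y_i$ has the law of the largest weight in $\mathcal P_i$.
\end{lemma}

\begin{proof}
Replace the weights, one site at a time, by independent copies, one for each family. Given all other weights, disjointness shows that $Y$ changes from $\max_if_i(\omega_x)$ to $\max_if_i(\omega_x^{(i)})$, with nondecreasing $f_i$. The sets $\{f_i>u\}$ are nested half-lines, so the second variable is stochastically larger.
\end{proof}

\begin{lemma}\label{lem:loc}
Let $n\ge n_0$, $s\ge a(n)$ and $B=B(n,s)$. Outside an event of probability $Ce^{-s/r(n)}$, every path with endpoints in $2B$ and weight at least $-s$ lies in $CB$, and all its subpaths have weight in $[-Cs,Cs]$.
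\end{lemma}

\begin{proof}
Let $\lambda=1/(Ar(n))$ and $v=\fl{np}$. Consider such a path which starts near the net point $x_0$, passes near $x_1$ and ends near $x_2$. By Lemmas~\ref{lem:max} and~\ref{lem:BK} and \eqref{eq:skeleton}, it exists with probability at most $Ce^{\lambda(Cs-\Sigma/2)}$, where
\[
\Sigma=\Delta(x_1-x_0+2v)+\Delta(x_2-x_1+2v).
\]
For $j\ge1$, the triples with $\Sigma\le js$ lie in $CjB$, and there are at most $Cj^D$ of them. Since $\lambda s\ge1/A$, the triples with $\Sigma\ge C's$ contribute at most $Ce^{-s/r(n)}$ for a large constant $C'$. This confines the path to $CB$.

By Lemma~\ref{lem:max} and \eqref{eq:upper}, all passage times between points of $CB$ are at most $C''s$, outside an event of the same order of probability. A subpath is bounded below by subtracting the two remaining pieces from the whole path.
\end{proof}

\subsection{From long paths to short paths}
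To pass from limiting rates to a fixed distance, we split a path into two families of pieces with equal displacement. This device comes from Burago \cite{Bur} and was used in homogenization by Tran and Yu \cite{TY}. The summation over skeletons is in the spirit of Alexander \cite{Ale}. We use the Hobby--Rice theorem \cite{HR}: an absolutely continuous curve in $\R^k$ can be cut at $k$ points, and its arcs divided into two classes, so that each class carries half of the total increment. Let $k_0=4(D+3)$.

\begin{lemma}\label{lem:half}
Let $m\ge n_0$, $v=\fl{mp}$, $B=B(m,a(m))$ and $q\ge2$. Let $z\in qB\cap\Z_+^D$, $u\ge0$ and $1/(qa(m))\le\lambda\le1/(Ar(m))$. Define the superadditive function $\phi(z,u)=\log\E e^{\lambda\min(X(z),u)}$ and its rate $\Phi=\lim_k\phi(kz,ku)/k$. Then $\phi_0=\phi(z+k_0v,u)$ satisfies
\[
\max(\phi_0,\phi_0/2)\ge\Phi-C\big(\lambda a(m)+\log q\big).
\]
\end{lemma}

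\begin{proof}
Write $a=a(m)$, $z_j=2^jz+k_0v$, $\phi_j=\phi(z_j,2^ju)$ and $\eps_j=2^{-j-1}/q$. We prove that
\begin{equation}\label{eq:rec}
\phi_{j+1}\le2(1-\eps_j)\phi_j+C\big(\lambda a+\log(1/\eps_j)\big).
\end{equation}
The lemma follows by iteration, since $\liminf2^{-j}\phi_j\ge\Phi$ and $\prod(1-\eps_j)\ge1/2$.

Along an optimal path to $z_{j+1}$, interpolate position and accumulated weight linearly. Apply the Hobby--Rice theorem to this curve in $\R^{D+1}$, and remove the steps which contain a cut. We get $D+2$ pieces, possibly trivial, in two classes with total weights $G_1,G_2$. There are also at most $D+1$ single steps, with weights $\xi_l$. Since the weight was halved,
\[
\min\big(X(z_{j+1}),2^{j+1}u\big)\le\min(G_1,2^ju)+\min(G_2,2^ju)+\sum_l\xi_l^+ .
\]
The \emph{skeleton} consists of the division into classes and of net points $x_1,\dots,x_{D+1}$ within $2\eta B$ of the cuts. Put $x_0=0$, $x_{D+2}=z_{j+1}$, $w_i=x_{i+1}-x_i+2v$ and $\Sigma=\sum\Delta(w_i)$.

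We bound the contribution of one skeleton to $e^{\phi_{j+1}}$. By Lemma~\ref{lem:BK}, the pieces and steps may be treated as independent. Each single step contributes at most $\E e^{\lambda X^*(x_l,x_l)}\le Ce^{C\lambda a}$. By Lemma~\ref{lem:max}, at the cost of another factor $Ce^{C\lambda a}$, the pieces may be replaced by independent copies of $X(w_i)$.

For a class with $k$ pieces, $z_j-\sum w_i$ lies in $(k_0/2-2k)v+\frac14B$, and $k_0/2-2k\ge2$. By \eqref{eq:a} and superadditivity, the passage time over this remaining displacement is at least $-Ca$ with probability at least $1/2$. By concatenation, the class therefore contributes at most $Ce^{C\lambda a}e^{\phi_j}$.

Alternatively, we can drop the truncation and use \eqref{eq:skeleton}, as the sum of all the $w_i$ lies in $(C/\eps_j)B$. So the skeleton contributes at most
\[
Ce^{C\lambda a}\min\big\{e^{2\phi_j},\,e^{\lambda(Ca/\eps_j-\Sigma/2)}\big\}\le Ce^{C\lambda a}\,e^{2(1-\eps_j)\phi_j}\,e^{-\eps_j\lambda\Sigma/2}.
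\]
By \eqref{eq:skeleton}, at most $(C/\eps_j+i)^C$ skeletons have $\Sigma\le ia$. Since $\eps_j\lambda a\ge\eps_j^2$, the last factors sum to at most $\eps_j^{-C}$. This proves \eqref{eq:rec}.
\end{proof}

\begin{corollary}\label{cor:half}
There are constants $n_1\ge n_0$ and $C_1,C_2\ge1$ with the following properties.
\begin{itemize}
\item[(a)] For $n_1\le m\le n$, we have $a(n)\le C_1\big(a(m)+r(n)\log(2n/m)\big)$.
\item[(b)] Let $n_0\le m\le\ell$ and $\rho=r(\ell)\ge2Ar(m)$. If $H\ge C_2\big(a(m)/\rho+\log(2\ell/m)\big)$, then some $u\in[H\rho/4,H\rho]$ satisfies
\[
\PP\big(X(\fl{4H\ell p})\ge u\big)\ge2e^{-1.01u/\rho}.
\]
\end{itemize}
\end{corollary}

\begin{proof}
(a) Let $m<n'\le n$ and $z\in n'p+\frac12B(n',s)$. Put $m'=m/(8k_0)$ and $s'=s+a(m)$. The point $z'=z-k_0\fl{m'p}$ lies in $n'p+\frac34B(n',s')$. So it has positive coordinates and $\Delta(z')\le s'$. Apply Lemma~\ref{lem:half} to $z'$ at the scale $m'$, with
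\[
u=0,\qquad\lambda=1/(Ar(n)),\qquad q=C(n/m)(1+s'/r(n)).
\]
This is allowed because $a(m')\ge r(n)m'/n$. Jensen's inequality and the shape theorem give $\Phi\ge-\lambda s'$. Hence $\psi_\lambda(z)\ge-2s-C(a(m)+r(n)\log q)$.

By \eqref{eq:upper}, $\psi_{A\lambda}(z)\le2s+2r(n)$, and so $\E X(z)^+\le2s+3r(n)$. Lemma~\ref{lem:extra} gives $\alpha\le\psi_{A\lambda}-2\psi_\lambda+A$. Therefore
\[
\E|X(z)|=\alpha(z)+2\E X(z)^+\le10s+C\big(a(m)+r(n)\log q\big).
\]
We conclude using $Cr(n)\log(1+s'/r(n))\le s'+C'r(n)$.

(b) Since $\rho>1/\lambda_1$, continuity in $\lambda$ gives $\Psi_{1/\rho}(p)=\rho/\ell$. Thus $\E e^{X(\fl{Np})/\rho}=e^{N/\ell+o(N)}$. For each large $N$ there is then $u'\ge N\rho/(2\ell)$ with
\[
\PP\big(X(\fl{Np})\ge u'\big)\ge e^{-u'/\rho}.
\]
Otherwise, using also the tail bound $e^{CN-2u'/\rho}$, that expectation would be at most $e^{N/(2\ell)}+CN$.

Let $u_0=H\rho$, $\lambda=2/\rho$ and $z=\fl{4H\ell p}-k_0\fl{mp}$. Fix $N$ so large that $u'\ge u_0$. To reach $kz$, first concatenate $\lceil ku_0/u'\rceil$ copies of the above event. This has probability at least $e^{-kH-o(k)}$ and takes time at most $2kH\ell+N$. The remaining displacement is $k(n''p+O(1))$ with $n''\ge H\ell$. Its passage time is at least $-Ck$ with probability tending to one. So the rate in Lemma~\ref{lem:half}, with $u=u_0$, satisfies $\Phi\ge\lambda(u_0-C)-H\ge H-C$.

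That lemma, with $q=CH\ell/m$, gives $\phi_0\ge0.999H$ if $C_2$ is large. If the conclusion failed, we would have
\[
e^{\phi_0}\le e^{H/2}+\int_{u_0/4}^{u_0}2\lambda e^{\lambda u-1.01u/\rho}\,du\le e^{H/2}+5e^{0.99H},
\]
which is impossible for large $H$.
\end{proof}

\section{Growth of the fluctuation scale}\label{sec:growth}

The \emph{geodesic} between two points is the lexicographically first optimal path. Its subpaths are geodesics. It remains the geodesic if weights on it are increased or weights off it are decreased.

\subsection{A jump in a bounded sequence can be located}
The way we use the next lemma is inspired by packing bounds for private counters \cite{DNPR}.

\begin{lemma}\label{lem:jump}
There are absolute constants $c_0,C_0>0$ with the following property. Let $0<u\le U$, $k\ge C_0U/u$ and $K=2^k$. To every $S:\{0,\dots,K-1\}\to[-U,U]$ one can assign a set $\mathcal E(S)$ of at most $e^{-c_0k}K$ indices so that, if two such sequences satisfy
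\begin{equation}\label{eq:jump}
S'_j=S_j+\xi\one_{\{j>i\}}\quad\text{for all $j$, with }\xi\ge u,
\end{equation}
then $i\in\mathcal E(S)\cup\mathcal E(S')$.
\end{lemma}

\begin{proof}
Let $\{i\}=I_0\subset\dots\subset I_k$ be the dyadic intervals containing $i$, and let $J_l=I_l\setminus I_{l-1}$. Write $\bar S(I)=\max_IS$. Call the level $l$ \emph{unbalanced} if $|\bar S(I_{l-1})-\bar S(J_l)|>u/4$. This depends only on $I_l$. Put $i$ in $\mathcal E(S)$ if it has at least $k/20$ unbalanced levels, or if $J_l$ and $J_{l+1}$ lie on opposite sides of $i$ for fewer than $k/3$ values of $l$.

Choose $i$ uniformly, revealing $I_{k-1},I_{k-2},\dots$ by fair coin tosses. The second condition has exponentially small probability. At each unbalanced level, the maximum drops by more than $u/4$ with probability $1/2$. It can do so at most $8U/u\le k/100$ times. So the first condition also has exponentially small probability.

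Suppose that \eqref{eq:jump} holds and that $i$ is in neither set. Then for some $l$ the intervals $J_l,J_{l+1}$ lie on opposite sides of $i$, and the levels $l,l+1$ are balanced for both sequences. For both sequences, $\bar S(J_{l+1})-\bar S(J_l)\in[-u/4,u/2]$. But the two values differ by $\xi\ge u$, a contradiction.
\end{proof}

Let $S(\omega)$ be a sequence determined by the environment. Suppose that for each $i$ we have coupled environments $\omega^-,\omega^+$, each with density at most $e^{H'}$ relative to $\PP$. Under the hypotheses of the lemma, for uniformly chosen $i$,
\begin{equation}\label{eq:packing}
\PP\big(S(\omega^-),S(\omega^+)\text{ are bounded by $U$ and satisfy \eqref{eq:jump}}\big)\le2e^{H'-c_0k}.
\end{equation}

\begin{lemma}\label{lem:div}
We have $r(n)\to\infty$.
\end{lemma}

\begin{proof}
Suppose that $r$ is bounded. Then $a(N)\le C\log N$ by Corollary~\ref{cor:half}(a). For large $k$ let $\ell=\lceil\sqrt k\,\rceil$ and $N=K\ell+D$. Let $S_j$ be the weight of the first $j\ell$ steps of the geodesic from $0$ to $\fl{Np}$.

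The probability that some path from $0$, made of $n$ stretches of $R$ steps, has low vertices in at most $\delta n$ stretches is at most $2^n8^{-(1-\delta)n}(R+1)^{D\delta n}$. This tends to zero for small $\delta$. So there is $c_1>0$ such that, with probability at least $c_1$ over $\omega$ and $i$, the geodesic has at least $c_1\ell$ low vertices at times in $[i\ell,(i+1)\ell)$.

Let $\omega^-=\omega$, and obtain $\omega^+$ by raising all low vertices of the geodesic at those times. The geodesic does not change. Given $\omega^+$ and $i$, there are thus at most $2^\ell$ possible sets of raised sites, and so $\omega^+$ has density at most $e^{C\ell}$. With probability at least $c_1$, \eqref{eq:jump} holds with $u=c\ell$.

Apply Lemma~\ref{lem:loc} with $s$ a large multiple of $k$. It shows that both sequences are bounded by $U=Ck$ with probability at least $1-c_1/2$. Now \eqref{eq:packing} gives $c_1/2\le2e^{C\ell-c_0k}$, which is false for large $k$.
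\end{proof}

\subsection{Inserting a jump at a large scale}
We organize the induction by record scales, an idea taken from \cite{BSS}. Let $b=2\max(A,C_1)$ and, for a large parameter $T$, let $t_j=n_1e^{jT}$. Call $j\ge1$ a \emph{record} if
\[
r(t_i)\le b^{i-j}r(t_j)\qquad\text{for }0\le i\le j .
\]
Iterating Corollary~\ref{cor:half}(a) shows that, at a record,
\begin{equation}\label{eq:record}
a(t_j)\le C_1^ja(t_0)+2C_1T\sum_{i=1}^jC_1^{j-i}r(t_i)\le CT\,r(t_j),
\end{equation}
with $C$ independent of $T$.

\begin{proposition}\label{prop:record}
There is $J$ such that, for all sufficiently large $T$, every record $j$ is followed by another record in $\{j+1,\dots,j+J\}$.
\end{proposition}

\begin{proof}
All constants below are independent of $T$ and $j$, and $T$ is chosen last. Suppose that there is no such record. The first $i\ge1$ with $r(t_{j+i})\ge b^ir(t_j)$ would give one. So, using \eqref{eq:record} and Corollary~\ref{cor:half}(a),
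\begin{equation}\label{eq:norecord}
r(t_{j+i})\le b^ir(t_j),\qquad a(t_{j+i})\le Cib^iT\,r(t_j),\qquad1\le i\le J .
\end{equation}
We shall contradict \eqref{eq:packing}. Steps 1--4 use only the case $i=1$ of \eqref{eq:norecord}.

\smallskip
\emph{Step 1: a favorable block.}
By the pigeonhole principle there is $\ell\in[t_j,t_{j+1}/T^2]$ with $r(T^2\ell)\le1.01\rho$, where $\rho=r(\ell)$. Apply Corollary~\ref{cor:half}(b) with $m=t_{j-1}$ and $H=C_3T$. Choose $C_3$ so large that its hypothesis holds and that the resulting $u$ is at least $a(t_{j+1})$. Note that $u\asymp T\rho$.

Put $n=4H\ell$ and $v=\fl{np}$. By Lemma~\ref{lem:loc} with $s=2u$, there is $C_4$ such that
\[
E=\{X(v)\ge u\text{ and the geodesic from $0$ to $v$ lies in }C_4B(n,u)\}
\]
has probability at least $e^{-1.01u/\rho}$.

Let $M\ge C_4+1$ be a large integer, to be fixed in Step 4. Until then, constants $C$ do not depend on $M$. Put $n'=24Mn$ and $B'=B(n',8(C_4+1)u)$. For large $T$ we have $n'\le T^2\ell$. Moreover $\frac14B'$ contains the sets $lv+C_4B(n,u)$, $0\le l\le3M$, together with their lattice neighbors.

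\smallskip
\emph{Step 2: a slab in a typical environment.}
Let $z_l=\fl{2ln'p}$ and $K=2^k$, where $k$ is fixed in Step 5. By \eqref{eq:a} and superadditivity, $\E|X(z_l-z_{l-1})|\le Cu$. Hence $\alpha(z_{2K})\le2KCu$. As $\alpha\ge0$, some $l\in(2K,4K]$ satisfies $\alpha(z_{l-1})-\alpha(z_l)\le Cu$. Set $w=z_l$ and $V=z_l-z_{l-1}$. For $0\le i<K$, let $S_i$ be the weight of the first $i\tau(V)$ steps of the geodesic from $0$ to $w$.

Fix $i$, and consider the slab of times $[i\tau(V),(i+1)\tau(V))$. The variable
\[
X_0=\max_{\tau(x)=i\tau(V)}\big[X(0,x)+X(x+V,w)\big]
\]
has the law of $X(w-V)$. Both $X_0$ and its first maximizer $x_*$ depend only on weights outside the slab. Put $o=x_*+\fl{n'p}$ and $\Pi=o+\frac14B'$, which is a subset of the slab. Lemma~\ref{lem:max} and \eqref{eq:upper} give, conditionally on the weights outside,
\begin{equation}\label{eq:Pi}
\PP\Big(\max_{y,y'\in\Pi}X(y,y')\ge Cu+\zeta\Big)\le4e^{-\zeta/(1.01\rho)},\qquad\zeta\ge0 .
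\end{equation}
We claim that, with probability at least $0.9$, the following hold for all $y,y'\in\Pi$:
\begin{gather}
X(0,w)\le X_0+Cu,\qquad X(y,y')\le Cu,\label{eq:t1}\\
X(0,y)\le X(0,x_*)+Cu,\qquad X(y,w)\le X(x_*+V,w)+Cu,\label{eq:t2}\\
\min\big\{X(x_*,o),\ X(o+Mv,o+2Mv),\ X(o+3Mv,x_*+V)\big\}\ge-Cu.\label{eq:t3}
\end{gather}

The variable $X(0,w)-X_0$ is at least $X(x_*,x_*+V)$. Its mean is at most $Cu$ by the choice of $w$. Hence $\E|X(0,w)-X_0|\le Cu$. Together with \eqref{eq:Pi}, this gives \eqref{eq:t1}.

For \eqref{eq:t2}, reveal the slab in order of time until some $y\in\Pi$ has $X(0,y)>X(0,x_*)+\zeta$. With conditional probability at least $1/2$ we then have $X(y,x_*+V)\ge-Cu$, and so $X(0,w)>X_0+\zeta-Cu$. This is unlikely when $\zeta$ is a large multiple of $u$. The second bound in \eqref{eq:t2} is symmetric. Finally, \eqref{eq:t3} follows from \eqref{eq:a}.

\smallskip
\emph{Step 3: planting.}
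For $1\le l\le3M$, block $l$ is the rectangle from $o+(l-1)v$ to $o+lv$, without its last point. To \emph{plant} it, replace its weights by a translated sample of $\PP(\cdot\mid E)$, independently for different blocks. The vertices of the geodesic across the block are called \emph{planted}.

Given that geodesic and its weights, the other weights of the sample are i.i.d.\ conditioned on a decreasing event. By the Harris inequality and Strassen's theorem, we can couple them to be at most the original weights. Thus planting increases weights only at planted vertices.

Divide the blocks into three consecutive groups of $M$. Obtain $\omega^+$ by planting all three groups. Obtain $\omega^-$ by planting the first and third only, with the same samples. Both environments have density at most $\PP(E)^{-3M}\le e^{4MH}$.

\smallskip
\emph{Step 4: the two geodesics agree outside the slab.}
A \emph{visit} to a group is a path with endpoints in $\Pi$ whose vertices lie in the time interval of that group. Given the weights outside the slab, the weights in this time interval have density at most $e^{1.01Mu/\rho}$ after planting. Take $M$ and then $T$ large. By \eqref{eq:Pi} and Lemma~\ref{lem:BK}, with probability at least $0.9$ each planted group satisfies:
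\begin{itemize}
\item no visit has weight at least $1.1Mu$;
\item no two disjoint visits both have weight at least $0.7Mu$.
\end{itemize}
Indeed, $1.1/1.01$ and $1.4/1.01$ both exceed $1.01$. Assume these properties and \eqref{eq:t1}--\eqref{eq:t3}.

Consider a path from $0$ to $w$ in $\omega^\pm$. For each group whose planted vertices it meets, take the visit from the first such vertex to the successor of the last. The rest of the path avoids planted vertices. So by \eqref{eq:t1} and \eqref{eq:t2}, the weight of the path is at most $X_0+Cu$ plus the weights of these visits. Comparing with the path through the corners of the blocks, and using \eqref{eq:t3}, the passage times $X_\pm$ from $0$ to $w$ in $\omega^\pm$ satisfy
\[
X_+\ge X_0+(3M-C)u,\qquad X_0+(2M-C)u\le X_-\le X_0+(2.2M+C)u .
\]
We now fix $M$ large. Then $X_+-X_-\ge u$ and $X_\pm\ge X_0$. Also, each of the two geodesics must make visits of weight at least $0.7Mu$ to the first and to the third group.

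The geodesics therefore share a vertex in the first group and a vertex in the third. The environments differ only in the second group. So the geodesics coincide before the first shared vertex and after the second. Hence $S(\omega^-)$ and $S(\omega^+)$ satisfy \eqref{eq:jump}, with $\xi=X_+-X_-$.

\smallskip
\emph{Step 5: conclusion.}
Take $k=\lceil C_5T\rceil$, with $C_5$ so large that $2e^{4MH-c_0k}\le0.1$. Put $N=8Kn'$. Then $N\le t_{j+J}$ for $J=\lceil C_5\rceil+2$, and this is our choice of $J$.

By \eqref{eq:norecord}, $r(N)\le C\rho$ and $a(N)\le CT\rho$. Apply Lemma~\ref{lem:loc} at the scale $N$ with $s=C_6T\rho$. If $C_6$ is large, then $\PP(X_0<-s)\le0.05$, and the exceptional event of that lemma has probability at most $0.01e^{-4MH}$. So, with probability at least $0.9$, both sequences $S(\omega^\pm)$ are bounded by $U=Cu$.

For large $T$ we have $k\ge C_0U/u$. The event in \eqref{eq:packing} has probability at least $0.7$, while the right-hand side is at most $0.1$. This is the contradiction.
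\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:scale}]
By Lemma~\ref{lem:div}, we can fix $T$ so large that Proposition~\ref{prop:record} applies and $j=1$ is a record. Records then occur with bounded gaps. This gives the lower bound in \eqref{eq:ratio}. With \eqref{eq:record} it also gives $a(n)\le Cr(n)$.

Put $B_n=B(n,a(n))$. This set contains a ball of radius $cn^\chi$. We prove \eqref{eq:tails} for all $z\in np+\frac18B_n$. By \eqref{eq:upper} and \eqref{eq:a}, both $\psi_{1/r(n)}(z)$ and $\alpha(z)$ are at most $Cr(n)$. Lemma~\ref{lem:extra} then gives $\psi_{-1/(Ar(n))}(z)\ge-Cr(n)$. This proves the exponential bound.

For a large constant $H$, apply Corollary~\ref{cor:half}(b) with $\ell=n/(8H)$ and $m=c\ell$. With probability at least $e^{-2H}$,
\[
X(\fl{np/2})\ge\tfrac14H\,r(n/(8H))\ge cH^\chi r(n).
\]
Independently, $X(\fl{np/2},z)\ge-Cr(n)$ with probability at least $1/2$, by \eqref{eq:a}. Taking $H$ large in terms of $M$ completes the proof.
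\end{proof}

Since $\E X(z)^-\ge\E X(z)^+$, these bounds and the Paley--Zygmund inequality also give $c_2>0$ such that, for large $n$,
\begin{equation}\label{eq:lower}
\PP\big(X(z)\le-c_2r(n)\big)\ge c_2,\qquad z\in np+\tfrac18B_n .
\end{equation}

\section{The compensator}\label{sec:comp}

Call a path \emph{$(n,\Lambda)$-tame} if it lies in $\Lambda B_n$, all its subpaths have weight in $[-\Lambda r(n),\Lambda r(n)]$, and its displacement is within distance $\log n$ of $np$. Consider a geodesic with such a displacement and with endpoints in $2B_n$. By Lemma~\ref{lem:loc}, it is tame with probability tending to one as $\Lambda\to\infty$, uniformly in large $n$.

For exponential weights in the plane, the BK inequality was used in \cite{BHS} to bound the number of disjoint geodesics. We combine it with Alon's necklace theorem \cite{Alon}: given $D$ nonatomic measures on an interval and an integer $q$, one can make $D(q-1)$ cuts and distribute the pieces into $q$ shares which are equal for each measure.

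\begin{lemma}\label{lem:disjoint}
For all $\Lambda,\eps>0$ there is $k$ such that, for large $n$, the probability that there are $k$ pairwise disjoint $(n,\Lambda)$-tame paths is less than $\eps$.
\end{lemma}

\begin{proof}
By \eqref{eq:ratio}, we can fix $q$ with $\Lambda r(n)/q\le c_2r(n/q)/2$ for all large $n$. Let $m=\delta n$, with $\delta$ small, and take a net for $B_m$.

Split each tame path into $q$ shares of equal displacement, and round the cuts to lattice points. There are at most $Dq$ pieces. The \emph{type} of the path records net points $x_i$ near the endpoints of the pieces, the division into shares, and the weights of the pieces rounded down to multiples $u_i$ of $r(m)$. The number of types is at most some $\mathcal N=\mathcal N(\Lambda,q,\delta)$.

Suppose that $k$ disjoint tame paths exist with probability at least $\eps$. Then, for some fixed type, at least $k/\mathcal N$ disjoint paths of that type exist with probability at least $\eps/\mathcal N$. By Lemma~\ref{lem:BK}, each piece of this type satisfies
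\[
\PP\big(X^*(x_i,x_{i+1})\ge u_i\big)\ge(\eps/\mathcal N)^{\mathcal N/k}.
\]
One of the shares has $\sum u_i\ge-\Lambda r(n)/q-Dqr(m)$. Let $z$ be the sum of the vectors $x_{i+1}-x_i+2\fl{mp}$ over this share. Then $z\in(n/q)p+CqB_m$. By \eqref{eq:ratio}, this set lies in $(n/q)p+\frac18B_{n/q}$ for small $\delta$.

Apply Lemma~\ref{lem:max} with $\zeta=\sqrt{r(m)r(n)}$, and concatenate:
\[
\PP\Big(X(z)\ge-\frac{\Lambda r(n)}q-Dq\big(r(m)+2\zeta\big)\Big)\ge\Big[\Big(1-\frac{13a(m)}\zeta\Big)^2\Big(\frac\eps{\mathcal N}\Big)^{\mathcal N/k}\Big]^{Dq}.
\]
Choose $\delta$ small and then $k$ large. The threshold on the left then exceeds $-c_2r(n/q)$, and the right-hand side exceeds $1-c_2$. This contradicts \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:comp}]
Suppose that $\alpha(z)-\alpha(z')\ge\eps r(t)$ along a sequence $t\to\infty$. Choose $m\to\infty$ with $s\ll m\ll t$, and let $v_0=\fl{mp}$. Passing to a subsequence, we may assume that
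\[
\beta_i=\lim\alpha(z+iv_0)/r(t)
\]
exists for every $i\ge0$. By subadditivity and Proposition~\ref{prop:scale}, the $\beta_i$ are nonincreasing and $\beta_1\le\beta_0-\eps$. They are also nonnegative. Given $\delta>0$, fix $i_0\ge1$ with $\beta_{i_0}-\lim_i\beta_i\le\delta$.

Put $v=i_0v_0$, $y_j=z+jv$ and $Y(i,j)=X(iv,y_j)$. Let $\Gamma_i$ be the geodesic from $iv$ to $y_{i+1}$. For $i<j$ define the nonnegative variables
\begin{align*}
Z_j&=Y(j,j+1)-Y(j,j)-X(y_j,y_{j+1}),\\
Z_{ij}&=Y(i,j+1)-Y(i,i+1)-X(y_{i+1},y_{j+1}).
\end{align*}
By translation invariance, $\E Z_j\ge(\eps-o(1))r(t)$ and $\E Z_{ij}\le(\delta+o(1))r(t)$.

If $\Gamma_i$ and $\Gamma_j$ meet, exchanging their ends gives
\[
Y(i,i+1)+Y(j,j+1)\le Y(i,j+1)+Y(j,i+1).
\]
Also $Y(j,i+1)+X(y_{i+1},y_j)\le Y(j,j)$. On this event, therefore,
\begin{equation}\label{eq:cross}
Z_j\le Z_{ij}+X(y_{i+1},y_{j+1})-X(y_{i+1},y_j)-X(y_j,y_{j+1}).
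\end{equation}
For fixed $i,j$ the last three terms are $o(r(t))$ in probability.

Call $j$ \emph{good} if $Z_j\ge\eps r(t)/2$ and $\Gamma_j$ is $(\tau(z+v),\Lambda)$-tame. We have $\|Z_j\|_2\le Cr(t)$. By the Paley--Zygmund inequality, there are $\eps_1>0$ and $\Lambda$, depending on $\eps$ but not on $\delta$, such that each $j$ is good with probability at least $2\eps_1$ for large $t$. Hence, with probability at least $\eps_1$, at least $\eps_1k$ of the indices $1,\dots,k$ are good.

By Lemma~\ref{lem:disjoint}, we can choose $k$, independently of $\delta$, so that two good indices have intersecting geodesics with probability at least $\eps_1/2$. By \eqref{eq:cross}, some $Z_{ij}$ then exceeds $\eps r(t)/3$ with probability at least $\eps_1/2-o(1)$. Markov's inequality bounds this probability by $3k^2\delta/\eps+o(1)$. For small $\delta$ this is a contradiction.
\end{proof}

\section{Examples and applications}\label{sec:apps}

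Throughout this section (W1) and (W2) remain in force.

\subsection{Two-time correlations}
The theorem shows that correlations along a characteristic vary on the linear time scale.

\begin{corollary}
Let $t\to\infty$ and $t'\ge t$. Then $\Corr(L_t,L_{t'})\to1$ if and only if $t/t'\to1$, and $\Corr(L_t,L_{t'})\to0$ if and only if $t/t'\to0$.
\end{corollary}

\begin{proof}
If $t/t'\to1$, use Theorem~\ref{thm:main}(1). If $t/t'\to0$, Propositions~\ref{prop:scale} and~\ref{prop:comp} give $\|X_{0,t'}-X_{t,t'}\|_2=o(r(t'))$, and $X_{t,t'}$ is independent of $L_t$.

It remains to consider subsequences on which $t/t'$ has a limit in $(0,1)$. We may assume that $(X_{0,t},X_{t,t'},X_{0,t'})/r(t)$ converges, with all moments, to $(Y_1,Y_2,Y)$. Here $Y\ge Y_1+Y_2$, and $Y_1,Y_2$ are independent and unbounded above. So $Y$ is not an affine function of $Y_1$, and their correlation is not $1$.

By the Harris inequality, $\PP(Y_1>u,Y>u')\ge\PP(Y_1>u)\PP(Y>u')$. By Hoeffding's covariance formula, zero correlation would force independence. Then $\PP(Y\ge M)=\PP(Y\ge M\mid Y_1\ge2M)\ge\PP(Y_2\ge-M)$, which is absurd for large $M$.
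\end{proof}

\subsection{Corner growth model}
For nonnegative weights, the radius of the cluster at time $t$ in the direction $p$ is $R_t=\sup\{u:L_u\le t\}$. For $d=1$ the model describes the totally asymmetric exclusion process with step initial condition and general waiting times.

Let $s=o(t)$ and $u=t/g(p)$. Apply Theorem~\ref{thm:main}(1) on a window around $u$ whose length is $o(t)$ but much larger than $s+\sigma(t)$. By monotonicity, $R_{t'}=u+(t'-L_u)/g(p)+o(\sigma(t))$ in probability, uniformly for $|t'-t|\le s$. Hence
\[
\frac{R_{t+s}-R_t-s/g(p)}{\sigma(t)}\longrightarrow0\qquad\text{in probability.}
\]

\subsection{Flat initial conditions}
Here the characteristic direction is $p=(1/D,\dots,1/D)$. Let
\[
L^\flat_t=\max_{\tau(x)=0}L(x,\fl{tp}).
\]

\begin{theorem}
The standard deviation of $L_t^\flat$ is of order $\sigma(t)$, and all conclusions of Theorem~\ref{thm:main} hold for $L^\flat$.
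\end{theorem}

\begin{proof}
By symmetry we may take $h=g(p)(1,\dots,1)$. Then $\psi_\lambda$ and $\Delta$ are invariant under permutations of the coordinates. The $D$ cyclic shifts of $z\in\Z_+^D$ sum to $D\tau(z)p$. So for $\tau(z)\le4n$ and $\lambda=1/(Ar(n))$, \eqref{eq:skeleton} gives
\[
\psi_\lambda(z)\le Cr(n)-\Delta(z)/2,\qquad z\in C\big(1+\Delta(z)/r(n)\big)B_n .
\]
Let $X^\flat(y)=\max_{\tau(x)=0}X(x,y)$. Its law depends only on $n=\tau(y)$, so take $y=np+O(1)$. Sum Lemma~\ref{lem:max} over the net points near the hyperplane $\tau=0$, as in the proof of Lemma~\ref{lem:loc}. This gives $\E e^{\lambda X^\flat(y)}\le C$. Since $X^\flat(y)\ge X(y)$, both bounds in \eqref{eq:tails} hold for $X^\flat$. Its mean is superadditive in $n$ and is $o(n)$, so it is nonpositive.

The same sum shows that the optimal path starts in $\Lambda B_n$ with probability close to one for large $\Lambda$. By Lemma~\ref{lem:loc} it is then tame with probability close to one, for a larger $\Lambda$, provided that we require of the displacement only that its time be $n$.

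Lemma~\ref{lem:disjoint} remains true with this definition. In its proof, choose $q$ with $D\Lambda r(n)/q\le c_2r(n/q)/2$, and concatenate the $D$ cyclic shifts of $z$. Their sum is $D\tau(z)p$, where $D\tau(z)\ge n/q$ for small $\delta$, and \eqref{eq:lower} applies to it.

The proof of Proposition~\ref{prop:comp} now applies to $-\E X^\flat$, with $Y(i,j)=\max_{\tau(x)=\tau(iv)}X(x,y_j)$. Since $X^\flat(y')\ge X^\flat(y)+X(y,y')$, so does the proof of Theorem~\ref{thm:main}.
\end{proof}

\subsection{Directed first passage percolation}
We did not assume that the weights are nonnegative. Replacing $\omega$ by $-\omega$ proves Theorem~\ref{thm:main} for directed first passage times, under (W1) and the condition that an atom at the bottom of the support has mass less than $\vec p_c$. For this model, too, the result of \cite{CFP} was conditional on a limit theorem.

\begin{thebibliography}{99}

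\bibitem{AB} M.~Aizenman and D.~Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.} 108, 1987.

\bibitem{Ale} K.~Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25, 1997.

\bibitem{Alon} N.~Alon. Splitting necklaces. \emph{Adv. Math.} 63, 1987.

\bibitem{ABR} S.~Armstrong and A.~Bou-Rabee. Fluctuation bounds for rotationally invariant first-passage percolation. arXiv:2610.42124.

\bibitem{BFP} J.~Baik, P.L.~Ferrari and S.~P\'ech\'e. Limit process of stationary TASEP near the characteristic line. \emph{Comm. Pure Appl. Math.} 63, 2010.

\bibitem{BG} R.~Basu and S.~Ganguly. Time correlation exponents in last passage percolation. arXiv:1807.09260.

\bibitem{BGZ} R.~Basu, S.~Ganguly and L.~Zhang. Temporal correlation in last passage percolation with flat initial condition via Brownian comparison. \emph{Comm. Math. Phys.} 383, 2021.

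\bibitem{BHS} R.~Basu, C.~Hoffman and A.~Sly. Nonexistence of bigeodesics in planar exponential last passage percolation. \emph{Comm. Math. Phys.} 389, 2022.

\bibitem{BSeS} R.~Basu, T.~Sepp\"al\"ainen and X.~Shen. Temporal correlation in the inverse-gamma polymer. arXiv:2305.11086.

\bibitem{BSS} R.~Basu, V.~Sidoravicius and A.~Sly. Rotationally invariant first passage percolation: concentration and scaling relations. arXiv:2312.14143.

\bibitem{BK} J.~van den Berg and H.~Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22, 1985.

\bibitem{Bur} D.~Burago. Periodic metrics. \emph{Adv. Soviet Math.} 9, 1992.

\bibitem{Chen} W.-K.~Chen. A Gaussian convexity for logarithmic moment generating functions. Preprint, 2023.

\bibitem{CFP} I.~Corwin, P.L.~Ferrari and S.~P\'ech\'e. Universality of slow decorrelation in KPZ growth. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 48, 2012. arXiv:1001.5345.

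\bibitem{CGH} I.~Corwin, P.~Ghosal and A.~Hammond. KPZ equation correlations in time. arXiv:1907.09317.

\bibitem{CLW} I.~Corwin, Z.~Liu and D.~Wang. Fluctuations of TASEP and LPP with general initial data. \emph{Ann. Appl. Probab.} 26, 2016.

\bibitem{DV} D.~Dauvergne and B.~Vir\'ag. The scaling limit of the longest increasing subsequence. arXiv:2104.08210.

\bibitem{DL} R.~Durrett and T.~Liggett. The shape of the limit set in Richardson's growth model. \emph{Ann. Probab.} 9, 1981.

\bibitem{DNPR} C.~Dwork, M.~Naor, T.~Pitassi and G.~Rothblum. Differential privacy under continual observation. \emph{Proc. STOC}, 2010.

\bibitem{Fer} P.L.~Ferrari. Slow decorrelations in KPZ growth. \emph{J. Stat. Mech.} P07022, 2008.

\bibitem{FO} P.L.~Ferrari and A.~Occelli. Time-time covariance for last passage percolation with generic initial profile. arXiv:1807.02982.

\bibitem{FS} P.L.~Ferrari and H.~Spohn. On time correlations for KPZ growth in one dimension. arXiv:1602.00486.

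\bibitem{GRSST} N.~Gozlan, C.~Roberto, P.-M.~Samson, Y.~Shu and P.~Tetali. Characterization of a class of weak transport-entropy inequalities on the line. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 54, 2018. arXiv:1509.04202.

\bibitem{HR} C.~Hobby and J.~Rice. A moment problem in $L_1$ approximation. \emph{Proc. Amer. Math. Soc.} 16, 1965.

\bibitem{JRS} C.~Janjigian, F.~Rassoul-Agha and T.~Sepp\"al\"ainen. Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433.

\bibitem{KPZ} M.~Kardar, G.~Parisi and Y.-C.~Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} 56, 1986.

\bibitem{Mar} J.B.~Martin. Limiting shape for directed percolation models. \emph{Ann. Probab.} 32, 2004.

\bibitem{Marton} K.~Marton. Bounding $\bar d$-distance by informational divergence: a method to prove measure concentration. \emph{Ann. Probab.} 24, 1996.

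\bibitem{OAI} OpenAI. Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, 2026, github.com/openai/math.

\bibitem{PV} G.~Paouris and P.~Valettas. A Gaussian small deviation inequality for convex functions. \emph{Ann. Probab.} 46, 2018.

\bibitem{TY} H.V.~Tran and Y.~Yu. Optimal convergence rate for periodic homogenization of convex Hamilton--Jacobi equations. arXiv:2112.06896.

\end{thebibliography}

\end{document}
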